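\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}} (restated)\textbf{.}\itshape}{\par\medskip}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\F}{\mathbb{F}}

\title{Approximate Graph Coloring with Limited Bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study approximate graph coloring in the CONGEST model, where each edge of an $n$-node network carries $O(\log n)$ bits per round. For every fixed $\chi \geq 3$, we prove that coloring a $\chi$-colorable graph with $2\chi-2$ colors requires $\Omega(n^2/\log^2 n)$ rounds, whereas $\Ot(n^{3/2})$ rounds suffice for $2\chi-1$ colors. This gives the exact number of colors at which the problem stops being near-quadratic. Superlinear lower bounds were previously known only for approximation ratios below $4/3$.

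In addition, we determine the round complexity of every constant approximation ratio on general graphs. For each integer $k \geq 1$ and each ratio in $[k,k+1)$, it is $n^{1+1/(2^k-1) \pm o(1)}$. Even a ratio of $2^{\log^{1-\varepsilon} n}$ requires $n^{1-o(1)}$ rounds, although a ratio of $O(\log n)$ takes only polylogarithmically many rounds when messages are unbounded. All lower bounds are unconditional.
\end{abstract}

\section{Introduction}

We study the \emph{distributed approximate coloring} problem. Each vertex of a connected graph $G$ is a processor that initially knows only its own edges. The processors communicate along the edges in synchronous rounds, and each must output a color that differs from the colors of its neighbors. The goal is to finish in few rounds with a number of colors close to the chromatic number $\chi(G)$. Local computation is free, so NP-hardness plays no role, and the only obstacle is communication.

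\subsection{Approximate Coloring}

The problem is well understood in the LOCAL model, where messages may be arbitrarily long. An optimal coloring takes $O(n)$ rounds, and the network decomposition of Linial and Saks (1993) \cite{LS93} gives $O(\chi(G)\log n)$ colors in polylogarithmically many rounds. Coiteux-Roy et al.\ (2024) \cite{CDG24} settled the case of constantly many colors. They showed that coloring a $\chi$-colorable graph with $c$ colors takes $\widetilde{\Theta}(n^{1/k})$ rounds, where $k = \lfloor \frac{c-1}{\chi-1} \rfloor$. All of these algorithms send entire subgraphs to a single node, and hence rely on long messages.

\subsection{The CONGEST Model}

In the \emph{CONGEST model} \cite{Pel00}, each message has $O(\log n)$ bits. Every graph problem can be solved in $O(n^2)$ rounds by collecting all edges at one node. For several classical problems, this is nearly optimal, and it is natural to ask how much approximation helps.

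\begin{itemize}
    \item For minimum vertex cover, an exact solution requires $\Omega(n^2/\log^2 n)$ rounds \cite{CKP17}. A very recent preprint obtains a $(1+\varepsilon)$-approximation in a near-linear number of rounds \cite{MVC26}.
    \item For maximum independent set, ratios below $4/3$ require $\widetilde{\Omega}(n^2)$ rounds, and ratios below $2$ require $\widetilde{\Omega}(n)$ rounds. These bounds are due to Efron, Grossman, and Khoury (2020) \cite{EGK20}, who improved on Bachrach et al.\ (2019) \cite{BCD19}.
\end{itemize}

\paragraph{Approximate Coloring.} Censor-Hillel, Khoury, and Paz (2017) \cite{CKP17} proved that $3$-coloring a $3$-colorable graph requires $\Omega(n^2/\log^2 n)$ rounds, and extended this to every approximation ratio below $4/3$. The full version by Abboud, Censor-Hillel, Khoury, and Paz \cite{ACKP21} states the belief that such a lower bound should hold for looser approximations.

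To our knowledge, the question has remained open in both directions. For ratios of $4/3$ and above, the known lower bounds were inherited from the LOCAL model and are at most linear. On the other side, no constant ratio was known to be achievable in $n^{2-\Omega(1)}$ rounds. For example, the complexity of $4$-coloring a $3$-colorable graph was only known to lie between $\Omega(n)$ and $O(n^2)$.

\subsection{Our Contribution}

In this paper, we confirm that near-quadratic hardness extends beyond $4/3$, and we determine exactly where it ends.

\begin{theorem} \label{thm:threshold}
    In the CONGEST model, the following hold.
    \begin{enumerate}
        \item[(a)] For every fixed $\chi \geq 3$, coloring $\chi$-colorable graphs with $2\chi-2$ colors requires $\Omega(n^2/\log^2 n)$ rounds.
        \item[(b)] For every fixed $k \geq 1$, any graph $G$ can be colored with $k(\chi(G)-1)+1$ colors in $\Ot(n^{1+1/k})$ rounds.
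    \end{enumerate}
\end{theorem}

Thus, for $3$-colorable graphs, four colors take $\widetilde{\Theta}(n^2)$ rounds, while five colors take only $\Ot(n^{3/2})$ rounds. Furthermore, on general graphs, we obtain the optimal exponent for every constant ratio.

\begin{theorem} \label{thm:ratio}
    Fix an integer $k \geq 1$ and a real number $\rho \in [k,k+1)$. In the CONGEST model, $\rho$-approximate coloring can be solved in $\Ot(n^{1+1/(2^k-1)})$ rounds. It requires $n^{1+1/(2^k-1)-o(1)}$ rounds, even on graphs of constant diameter.
\end{theorem}

The exponent is $2$ for ratios in $[1,2)$, $4/3$ for ratios in $[2,3)$, $8/7$ for ratios in $[3,4)$, and so on. In particular, no constant ratio is achievable in near-linear time. Our last theorem covers growing ratios.

\begin{theorem} \label{thm:large}
    In the CONGEST model, $O(\log\log n)$-approximate coloring can be solved in $\Ot(n)$ rounds. For every fixed $\varepsilon \in (0,1)$, $2^{\log^{1-\varepsilon} n}$-approximate coloring requires $n^{1-o(1)}$ rounds, even on graphs of constant diameter.
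\end{theorem}

\begin{remark}
    The hard graphs in Theorems~\ref{thm:ratio} and~\ref{thm:large} have chromatic number $n^{o(1)}$, which is not constant. For fixed $\chi$ and at least $2\chi-1$ colors, we prove upper bounds only.
\end{remark}

\subsection{CONGEST vs.\ LOCAL}

For fixed $\chi \geq 3$, the two models have the same first threshold. In both, the trivial algorithm is nearly optimal exactly when at most $2\chi-2$ colors are allowed. On general graphs, however, they behave very differently. A logarithmic ratio takes polylogarithmic time in LOCAL, and almost linear time in CONGEST by Theorem~\ref{thm:large}. Therefore, the approach through network decompositions cannot be adapted to short messages.

\subsection{Overview of the Proofs} \label{subsec:overview}

In this subsection, we describe the ideas behind the proofs, ignoring $n^{o(1)}$ factors.

\paragraph{Peeling Layers.} Suppose that $z$ vertices are uncolored and that we have $T \geq n$ rounds. These vertices span at most $z^2$ edges, so a cut with more than $z^2/T$ edges is no obstacle to collecting them. We split the network along the narrower cuts, color each cluster optimally with a fresh palette, and postpone the vertices on the cuts. The number of uncolored vertices drops from $z$ to $z^2/T$. Starting from $z=n$, nothing is left after $k$ stages when $T = n^{1+1/(2^k-1)}$. If we also collect the edges that leave the uncolored set, the progress is slower, but all palettes can share one color.

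\paragraph{Constraints Without New Vertices.} For Theorem~\ref{thm:threshold}(a), we use the analysis of colorings of powers of $K_\chi$ by Brakensiek and Guruswami (2016) \cite{BG16} to simulate Boolean circuits. The issue is that such a simulation spends new vertices on every constraint, while a quadratic bound needs $n^2$ constraints on $n$ vertices. We therefore encode the input by edges alone. An individual constraint of this kind can be evaded, but it is enforced whenever its two ends are colored identically. We arrange that a cheating coloring must evade all constraints within a large group, and we apply the pigeonhole principle.

\paragraph{Stacking Several Cuts.} A single small cut cannot give a ratio above $2$, because its endpoints can be colored with their own palette. For Theorem~\ref{thm:ratio}, we build $k+1$ layers of sizes $s_0 < \dots < s_k$, where layer $i$ encodes an instance of multiparty set disjointness of size $s_i^2$. Each instance has its own cut, and the $i$-th cut has only $s_{i-1}$ edges. If all instances intersect, the layers can share one palette. If all are disjoint, each color is useful in essentially one layer. By a hybrid argument, a good algorithm must solve one of the instances, which takes $s_i^2/s_{i-1}$ rounds.

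\paragraph{Packing the Input into a Layer.} For the cuts to be small, a layer of size $s$ must store $s^2$ bits and still use only $n^{o(1)}$ colors. We store an $s \times s$ table in the edges of a Behrend-type graph, in such a way that selecting a row activates only the edges of that row. A PCP of proximity then verifies one entry of the selected row.

\subsection{Organization}

Section~\ref{sec:prelim} gives the definitions and the known results that we use. Section~\ref{sec:gather} shows how to collect subgraphs at cluster leaders, and Section~\ref{sec:algorithm} presents and analyzes the coloring algorithm. Section~\ref{sec:quadratic} proves the quadratic lower bound, and Section~\ref{sec:ratio} proves the lower bounds for general ratios. Section~\ref{sec:conclusion} closes with conjectures.

\section{Preliminaries} \label{sec:prelim}

We first fix the model and the problem.

\begin{definition}[CONGEST Model]
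    The network is a connected graph $G=(V,E)$ on $n$ nodes with distinct $O(\log n)$-bit identifiers. Each node knows $n$ and the identifiers of its neighbors. In each round, it performs arbitrary local computation and sends $O(\log n)$ bits to each neighbor.
\end{definition}

\begin{definition}[Approximate Coloring]
    In $\rho$-approximate coloring, each node outputs a positive integer that is at most $\rho\,\chi(G)$, and adjacent nodes must output different integers.
\end{definition}

Our algorithms are randomized, succeed with high probability, and do not need to know $\chi(G)$. Our lower bounds hold for success probability $2/3$, even with shared randomness.

We write $[m]=\{1,\dots,m\}$, and $\Ot$, $\widetilde{\Omega}$, $\widetilde{\Theta}$ hide polylogarithmic factors in $n$. For a function $b$ on vertices, we write $b(S)=\sum_{v\in S}b(v)$. For a weighted graph $H$, we denote by $e_H(S)$ the total weight of the edges leaving $S$, and we abbreviate $e_{G[W]}$ as $e_W$. By pipelining on a spanning tree, $M$ messages can be made known to all nodes of a connected subgraph in $O(M+n)$ rounds. We call this \emph{broadcasting}.

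The upper bounds use two known results on cuts.

\begin{proposition}[Sparsifiers \cite{KX16}] \label{prop:sparsifier}
    Let $\varepsilon \in (0,1)$ with $1/\varepsilon = \log^{O(1)} n$, and let $G'$ be a subgraph of the network. In $\log^{O(1)} n$ rounds on $G'$, one can compute with high probability an $\varepsilon$-sparsifier of $G'$. This is a subgraph $H \subseteq G'$ with $\Ot(n)$ edges and $O(\log n)$-bit weights such that $(1-\varepsilon)e_{G'}(S) \leq e_H(S) \leq (1+\varepsilon)e_{G'}(S)$ for all $S$.
\end{proposition}

\begin{proposition}[Congestion Approximators \cite{Rac02}; see \cite{She13}] \label{prop:racke}
    Every connected weighted graph $H$ on at most $n$ vertices has a family $\mathcal{S}$ of $O(n)$ cuts with the following property, where $\alpha=O(\log^3 n)$. For every real vector $b$ on the vertices with sum zero,
    \[
        \max_{S} \frac{|b(S)|}{e_H(S)} \leq \alpha \max_{S\in\mathcal{S}} \frac{|b(S)|}{e_H(S)},
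    \]
    where the first maximum is over all nonempty proper vertex subsets.
\end{proposition}

The lower bounds use the following three results.

\begin{proposition}[Set Disjointness \cite{CKS03}] \label{prop:disj}
    Suppose that $t \geq 2$ players hold sets $X_1,\dots,X_t \subseteq [K]$, which are promised either to be pairwise disjoint or to have an element common to all. Every randomized blackboard protocol that distinguishes the two cases with probability $2/3$ uses $\Omega(K/(t\log t))$ bits.
\end{proposition}

\begin{proposition}[Linear-Size Encoding \cite{Spi96}] \label{prop:code}
    There are an integer $c_0$ and a constant $\delta_0 \in (0,1)$ such that, for every $h$, there is a code $\Enc:\{0,1\}^h\to\{0,1\}^{c_0h}$ of relative distance at least $\delta_0$ that is computed by a circuit of size $O(h)$. The code is systematic, i.e., the message is a prefix of its encoding.
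\end{proposition}

\begin{proposition}[PCPs of Proximity \cite{BS08,Din07}] \label{prop:pcpp}
    For every $\delta_1>0$, there is $\gamma>0$ such that the following holds. For every Boolean circuit of size $M$, there is a list of at most $M\log^{O(1)}M$ tests, each reading $O(1)$ bits among the input bits and some auxiliary bits, with two properties. Every accepted input has an extension to the auxiliary bits that passes all tests. If an input differs from every accepted input in more than a $\delta_1$ fraction of its bits, then every extension fails at least a $\gamma$ fraction of the tests.
\end{proposition}

We also use the standard simulation argument \cite{ACKP21,EGK20}. Suppose that the nodes are divided among $t$ players, each of whom knows the edges at its own nodes, and that a fixed set of $C$ edges joins different players. Then the players can simulate $R \geq 1$ rounds with $O(RC\log n+t)$ bits. Within the same bound, they can check whether the output is a proper coloring from a given palette. A hard graph can be padded to a larger size by attaching leaves to one vertex, so we only construct hard graphs of convenient sizes.

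\section{Collecting Subgraphs} \label{sec:gather}

In this section, we partition the network into clusters whose leaders can learn a prescribed set of edges.

\subsection{Gathering at One Node}

First, we show that cuts are the only obstacle to gathering once $\Ot(n)$ rounds are affordable. The proof combines sparse connectivity certificates \cite{NI92,Par19}, flow computation from congestion approximators \cite{She13,GKK18}, and random delays \cite{LMR94}.

\begin{lemma} \label{lem:gather}
    Let $n \leq T \leq n^{O(1)}$, let $G[W]$ be connected, and let $r\in W$. Suppose that each $v\in W\setminus\{r\}$ holds $d(v)\leq n$ packets of $O(\log n)$ bits, and that $d(S)\leq T\cdot e_W(S)$ for all $S\subseteq W\setminus\{r\}$. Then $r$ can collect all packets in $\Ot(T)$ rounds, using only the edges of $G[W]$.
\end{lemma}

\begin{proof}
    We may assume that $T$ is an integer. Broadcast the numbers $d(v)$, and let $P$ be their sum. If $P\leq T$, broadcast the packets. Otherwise, we show how to deliver half of them with constant probability in $\Ot(T)$ rounds. The hypothesis still holds for the remaining packets, so $O(\log n)$ repetitions suffice.

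    \emph{Step 1: Thinning the network.} Let $f=\lceil P/T\rceil\leq n$. Repeat $f$ times: compute a $\frac12$-sparsifier of the remaining edges of $G[W]$, and move its edges, without weights, into a graph $G'$. Each repetition takes an edge from every cut that still has one. Hence, $e_{G'}(S)\geq\min\{e_W(S),f\}$ for all $S$, and $G'$ has $\Ot(nf)$ edges.

    For a vector $b$ on $W$ with sum zero, let $\|b\|=\max_S |b(S)|/e_{G'}(S)$. For a flow $g$ on $G'$, let $\partial g$ be its vector of net outflows. By the max-flow min-cut theorem, $\|b\|$ is the least congestion of a flow $g$ with $\partial g=b$. Our demand is $b(v)=d(v)$ for $v\neq r$ and $b(r)=-P$. Since $P\leq fT$, it satisfies $\|b\|\leq T$.

    \emph{Step 2: Computing a flow.} Broadcast a $\frac12$-sparsifier $H$ of $G'$. All nodes compute the same family $\mathcal{S}$ from Proposition~\ref{prop:racke}. Given a commonly known demand $b$ with $\|b\|\leq c$, we find a flow $\bar g$ of congestion at most $c$ with $\|b-\partial\bar g\|\leq c/2$.

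    To this end, all nodes run the multiplicative weights method \cite{AHK12} on the experts $(S,\sigma)\in\mathcal{S}\times\{\pm1\}$. Given the current distribution $w$ on the experts, they compute
    \[
        x=\sum_{S,\sigma} w_{S,\sigma}\,\frac{\sigma\mathbf{1}_S}{e_H(S)}.
    \]
    The flow $g$ sends $c$ units along each edge of $G'$ toward the endpoint with the smaller value of $x$, and nothing in case of a tie. Each node broadcasts the integer $\partial g(v)/c$, which takes $O(n)$ rounds in total. The gain of expert $(S,\sigma)$ is $\sigma\cdot(b-\partial g)(S)/e_H(S)\in[-4c,4c]$.

    The flow $g$ maximizes $\langle x,\partial g\rangle$ among flows of congestion at most $c$, so the weighted gain $\langle x,b-\partial g\rangle$ is at most zero. Therefore, after $O(\alpha^2\log n)$ iterations, every expert has average gain at most $c/(3\alpha)$. By Proposition~\ref{prop:racke}, the average flow $\bar g$ satisfies
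    \[
        |(b-\partial\bar g)(S)|\leq \tfrac{c}{3}\,e_H(S)\leq \tfrac{c}{2}\,e_{G'}(S) \quad\text{for all } S.
    \]
    We apply this to the residual demand with $c=T,T/2,T/4,\dots$ until $c\leq n^{-2}$. We route the rest on a spanning tree of $H$, with congestion at most $1$. The sum is a flow for the original demand with congestion at most $2T+1$. It is computed in $\Ot(n)$ rounds, and each node knows its values on the incident edges.

    \emph{Step 3: Moving the packets.} Each packet performs an independent random walk that stops at $r$. At any other node, it follows an outgoing edge with probability proportional to the flow on that edge. The flow leaving a node $v\neq r$ equals $d(v)$ plus the flow entering $v$. By induction on the number of steps, the expected number of departures from $v$ is thus at most the flow leaving $v$. Hence, each edge is crossed at most $2T+1$ times in expectation, and the expected total length of the walks is $\Ot(nfT)=\Ot(nP)$. By Markov's inequality, there is $L=\Ot(n)$ such that, with probability at least $1/2$, half of the packets arrive within $L$ steps.

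    We truncate the walks at $L$ steps and start each at a uniformly random time in $[T]$. The number of packets on a given edge at a given time is a sum of independent indicators with mean at most $3$. It is therefore $O(\log n)$ with high probability, and the walks take $O((T+L)\log n)$ rounds. Replaying the schedule backward tells each node which of its packets arrived.
\end{proof}

\subsection{Weighted Expander Decomposition}

Next, we remove the narrow cuts. We use the standard method of most balanced sparse cuts with decreasing thresholds; see, e.g., \cite{NS17}.

\begin{lemma} \label{lem:decomposition}
    Let $\mu:V\to\mathbb{R}_{>0}$ be known to all nodes, with $\max\mu/\min\mu \leq n^{O(1)}$. In $\Ot(n)$ rounds, all nodes can learn a partition of $V$ into clusters with at most $\mu(V)/8$ edges between different clusters, such that
    \[
        e_W(S)\geq\phi\cdot\min\{\mu(S),\mu(W\setminus S)\}
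    \]
    for every cluster $W$ and every $S\subseteq W$. Here, $\phi \leq 1$ and $\phi=\Omega(1/\log^2 n)$.
\end{lemma}

\begin{proof}
    Let $J=\Theta(\log^2 n)$ be a sufficiently large integer. Set $\varepsilon=1/J$, $\kappa=\frac{1+\varepsilon}{1-\varepsilon}\leq1.1$, and $\phi_j=\kappa^{-4(j-1)}/(8J)$. Note that $\phi_J=\Omega(1/J)$.

    We start with the single cluster $V$. In iteration $j=1,\dots,J$, we broadcast an $\varepsilon$-sparsifier $H_j$ of the graph formed by the edges inside clusters. For each cluster $W$ that is not yet final, all nodes choose the same nonempty set $S\subseteq W$ of maximum weight subject to $\mu(S)\leq\mu(W)/2$ and $e_{H_j}(S)\leq\phi_j\mu(S)$. They split $W$ into $S$ and $W\setminus S$. If there is no such set, $W$ becomes final and satisfies the claim with $\phi=\phi_J/2$. A split cuts at most $2\phi_1\mu(S)\leq\phi_1\mu(W)$ edges, so at most $J\phi_1\mu(V)=\mu(V)/8$ edges are cut overall.

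    It remains to show that all clusters become final. Fix a vertex, let $W_j$ be its cluster at the start of iteration $j$, and let $S_j$ be the set chosen in $W_j$. Suppose that iterations $j$ and $j+1$ both split its cluster and that $\mu(W_{j+2})>\mu(W_j)/2$. Then $W_{j+2}=W_j\setminus(S_j\cup S_{j+1})$, so $\mu(S_j\cup S_{j+1})<\mu(W_j)/2$. By the maximality of $S_j$,
    \begin{align*}
        \phi_j\bigl(\mu(S_j)+\mu(S_{j+1})\bigr)
        &< e_{H_j}(S_j\cup S_{j+1}) \\
        &\leq (1+\varepsilon)\bigl(e_{W_j}(S_j)+e_{W_{j+1}}(S_{j+1})\bigr)
        \leq \phi_j\bigl(\kappa\mu(S_j)+\kappa^{-3}\mu(S_{j+1})\bigr).
    \end{align*}
    Since $1-\kappa^{-3}\geq2(\kappa-1)$, we obtain $\mu(S_{j+1})<\mu(S_j)/2$. This can happen only $O(\log n)$ times in a row. Hence, within every $O(\log n)$ iterations, the cluster becomes final or loses half of its weight. The latter happens $O(\log n)$ times.
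\end{proof}

\subsection{Learning the Clusters}

A suitable choice of weights lets us combine the two lemmas.

\begin{lemma} \label{lem:learn}
    Let $n\leq T\leq n^{O(1)}$, and let $\emptyset\neq Z\subseteq Y\subseteq V$ be known to all nodes. Let $F$ be the set of edges of $G[Y]$ with an endpoint in $Z$. In $\Ot(T)$ rounds, one can partition $V$ into connected clusters, with fewer than $|Y||Z|/(2T)$ edges between different clusters, so that a leader in each cluster learns all edges of $F$ inside that cluster.
\end{lemma}

\begin{proof}
    Apply Lemma~\ref{lem:decomposition} with
    \[
        \mu=\frac{|Y|\cdot\mathbf{1}_Z+|Z|\cdot\mathbf{1}_Y+1/n}{T}.
    \]
    Since $\mu(V)\leq3|Y||Z|/T$, the number of cut edges is as claimed. The clusters are connected because $\mu$ is positive.

    Fix a cluster $W$. Each $v\in Z\cap W$ creates one packet for each of its neighbors in $Y\cap W$, and the other nodes create none. Let $d(v)$ be the number of packets of $v$. The leader $r$ is a node that maximizes $d$, and we let $\Delta=d(r)$. Consider any $S\subseteq W\setminus\{r\}$, and note that $d(S)\leq|Z|\Delta$ and $d(S)\leq|Y||S\cap Z|\leq T\mu(S)$. There are two cases.
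    \begin{itemize}
        \item If $r$ has at least $\Delta/2$ neighbors in $S$, then $e_W(S)\geq\Delta/2\geq d(S)/(2T)$, because $|Z|\leq T$.
        \item Otherwise, $W\setminus S$ contains at least $\Delta/2$ vertices of $Y$. Hence, $\mu(W\setminus S)\geq|Z|\Delta/(2T)\geq d(S)/(2T)$, and so $e_W(S)\geq\phi\, d(S)/(2T)$.
    \end{itemize}
    Therefore, Lemma~\ref{lem:gather} applies with $2T/\phi$ in place of $T$. The clusters use disjoint edges and run in parallel.
\end{proof}

\section{The Algorithm} \label{sec:algorithm}

We now present the algorithm behind all three upper bounds. See Algorithm~\ref{alg:main} for the pseudocode.

\subsection{Basic Strategy}

The algorithm computes a chain $V=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_k=\emptyset$, and we call $Z_{i-1}\setminus Z_i$ the $i$-th \emph{layer}. In the \emph{plain mode}, each layer has its own palette. In the \emph{sharing mode}, the leaders also color the neighbors of a layer, which allows the palettes to share one color. The latter adapts the hiding trick of \cite{CDG24}.

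\begin{algorithm}[t]
    \caption{$\textsf{COLORING}(k,T)$, in the plain mode or the sharing mode.}
    \label{alg:main}
    \begin{algorithmic}[1]
        \State $Z_0\gets V$
        \For{$i=1,\dots,k$, as long as $Z_{i-1}\neq\emptyset$}
            \State $Y\gets Z_{i-1}$ in the plain mode, and $Y\gets V$ in the sharing mode
            \State Apply Lemma~\ref{lem:learn} with $Z=Z_{i-1}$
            \State Each leader optimally colors the graph on its cluster formed by the learned edges
            \State Broadcast these colorings, obtaining $f_i:V\to[\chi(G)]$
            \State $Z_i\gets$ the vertices of $Z_{i-1}$ that have a neighbor in another cluster; broadcast $Z_i$
        \EndFor
        \For{each vertex $v$, lying in layer $i$}
            \If{the mode is plain} output $(f_i(v)-1)k+i$
            \ElsIf{$f_1(v)=\dots=f_i(v)=1$} output $1$
            \Else{} output $(f_j(v)-2)k+j+1$ for the largest $j\leq i$ with $f_j(v)\neq1$
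            \EndIf
        \EndFor
    \end{algorithmic}
\end{algorithm}

\subsection{Analysis}

The algorithm runs in $\Ot(kT)$ rounds. We first check its output, and then determine when the chain ends.

\begin{lemma} \label{lem:proper}
    If every vertex lies in a layer, Algorithm~\ref{alg:main} outputs a proper coloring. The largest color is at most $k\chi(G)$ in the plain mode, and at most $k(\chi(G)-1)+1$ in the sharing mode.
\end{lemma}

\begin{proof}
    The bounds on the colors are immediate. Consider an edge $uv$, where $u$ lies in layer $i$ and $v$ lies in layer $i'\geq i$. Since $u\notin Z_i$, this edge lies inside a cluster of stage $i$. Both endpoints are in $Z_{i-1}$, so the leader learned it, and $f_i(u)\neq f_i(v)$. In the plain mode, the output determines the layer and the color within the layer, so the claim follows.

    In the sharing mode, an output other than $1$ determines the index $j$ and the value of $f_j$. Suppose that $u$ and $v$ have the same output. If it has index $j=i$, then $f_i(u)=f_i(v)$. Otherwise, it has index $j<i$ or equals $1$, and then $f_i(u)=f_i(v)=1$. Both cases are impossible.
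\end{proof}

\begin{lemma} \label{lem:upper}
    The following can be computed with high probability:
    \begin{enumerate}
        \item[(a)] a coloring with $k(\chi(G)-1)+1$ colors in $\Ot(n^{1+1/k})$ rounds, for fixed $k$;
        \item[(b)] a coloring with $k\chi(G)$ colors in $\Ot(n^{1+1/(2^k-1)})$ rounds, for fixed $k$;
        \item[(c)] a coloring with $O(\chi(G)\log\log n)$ colors in $\Ot(n)$ rounds.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Each cut edge contributes at most two vertices to $Z_i$, so $|Z_i|<|Y||Z_{i-1}|/T$. In the sharing mode, this gives $|Z_k|<n(n/T)^k$, which equals $1$ for $T=n^{1+1/k}$. In the plain mode, it gives $|Z_i|/T<(|Z_{i-1}|/T)^2$, and hence $|Z_k|<T(n/T)^{2^k}$. This equals $1$ for $T=n^{1+1/(2^k-1)}$, and it is at most $1$ for $T=2n$ and $k=\lceil\log_2\log_2(2n)\rceil$. In all three cases, Lemma~\ref{lem:proper} applies.
\end{proof}

\section{The Quadratic Lower Bound} \label{sec:quadratic}

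Throughout this section, $\chi\geq3$ is fixed, and all colorings use the palette $[2\chi-2]$.

\subsection{Squares and Cubes}

Let $K_\chi^R$ be the graph on $[\chi]^R$ in which two tuples are adjacent if they differ in every coordinate. We call $K_\chi^2$ a \emph{square} and write its vertices as cells $(a_0,a_1)$, where $a_0$ is the row and $a_1$ is the column. We call $K_\chi^3$ a \emph{cube} and write its vertices as $(a_1,a_2,a_3)$.

\begin{definition}[Dominant Coordinate]
    In a proper coloring of $K_\chi^R$, a color is $i$-flat if all vertices of that color agree in coordinate $i$. An unused color is flat in every coordinate. Coordinate $i$ is dominant if at least $\chi-1$ colors are $i$-flat.
\end{definition}

The existence of a distinguished coordinate is the key idea of \cite{BG16}. We prove the two cases that we need, in the form in which we use them.

\begin{lemma} \label{lem:square}
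    Every proper coloring of a square has exactly one dominant coordinate.
\end{lemma}

\begin{proof}
    Any two cells of the same color share a row or a column, so each color class lies within one row or within one column. Hence, some coordinate is dominant. Suppose that both are. A color that is repeated in a row is not $1$-flat and appears in no other row. There are at most $\chi-1$ such colors, so some row has no repeated color. Similarly, some column has no repeated color. Apart from their common cell, every cell of this row is adjacent to every cell of this column. The row and the column therefore use $2\chi-1$ colors, a contradiction.
\end{proof}

We call the dominant coordinate the \emph{value} of the square. If the value is $1$, at most $\chi-2$ colors are $0$-flat, so at least $\chi$ colors are repeated in a column. Symmetrically, if the value is $0$, at least $\chi$ colors are repeated in a row.

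\begin{lemma} \label{lem:cube}
    Every proper coloring of a cube has a dominant coordinate.
\end{lemma}

\begin{proof}
    First, we show that a color class that is not flat in any coordinate has four points or lies in a Hamming ball of radius $1$. Any two of its points agree in some coordinate. If every two agreed in two coordinates, the class would lie on a line and be flat. So, up to symmetry, it contains $(a,b,c)$ and $(a,b',c')$ with $b\neq b'$ and $c\neq c'$. It also contains a point with first coordinate $a'\neq a$, which by symmetry is $(a',b,c')$. A point that agrees somewhere with each of these three points either lies in the ball around $(a,b,c')$ or equals $(a',b',c)$. If the last point is present, the class consists of these four points.

    Suppose that no coordinate is dominant. Assign each flat color to one coordinate in which it is flat, and let $\chi-m_i\leq\chi-2$ be the number of colors assigned to coordinate $i$. We can then find an $m_1\times m_2\times m_3$ box that contains no flat color. Assume that $2\leq m_1\leq m_2\leq m_3\leq\chi$. The number of colors available for the box is
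    \[
        s=m_1+m_2+m_3-\chi-2\leq S:=m_1+m_2-2.
    \]
    A ball centered in the box covers $L:=S+m_3$ of its points. A four-point class, or a ball centered outside the box, covers at most $\max\{4,m_3\}\leq L$ of them.

    Suppose that $m_2=2$. If $m_3=2$, then $s\leq1$ because $\chi\geq3$, and at most $4$ of the $8$ points are covered. If $m_3\geq3$, at most $2(m_3+2)<4m_3$ points are covered. Both cases are contradictions.

    Now suppose that $m_2\geq3$, so that $S>m_1$ and $\max\{4,m_3\}\leq L-2$. We claim that at most $SL-2$ points are covered. This is clear unless there are $S$ classes, each within a ball centered in the box. In that case, two centers share their first coordinate, and their balls have at least two common points in the box. On the other hand, let $x=m_1-1$ and $y=m_2-1$, so that $1\leq x\leq y$ and $y\geq2$. Then
    \[
        m_1m_2m_3-SL=m_3(xy+1)-(x+y)^2\geq(y+1)(xy+1)-(x+y)^2=(x-1)(y^2-y-x-1)\geq-1.
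    \]
    Hence, some point of the box is not covered, a contradiction.
\end{proof}

\subsection{Gadgets}

We represent a Boolean variable by a square. Its \emph{honest coloring} for the truth value $i\in\{0,1\}$ is $(a_0,a_1)\mapsto a_i$, which uses $\chi$ colors. We connect two squares, with cells $a$ and $b$, in two ways.
\begin{itemize}
    \item An \emph{equality link} joins $a$ to $b$ if $a_0\neq b_0$ and $a_1\neq b_1$. The honest colorings are proper on it if the two truth values are equal.
    \item An \emph{exclusion link} joins $a$ to $b$ if $a_0\neq b_0$, $a_0\neq b_1$, and $a_1\neq b_0$. The honest colorings are proper on it unless both truth values are $1$.
\end{itemize}

\begin{lemma} \label{lem:links}
    In every proper coloring, the following hold.
    \begin{enumerate}
        \item[(a)] Two squares joined by an equality link have the same value.
        \item[(b)] Two squares of value $1$ joined by an exclusion link are not colored identically.
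    \end{enumerate}
\end{lemma}

\begin{proof}
    For (a), suppose that the values are $0$ and $1$. At least $\chi$ colors are repeated in a row of the first square, and at least $\chi$ colors are repeated in a column of the second. Some color is of both kinds. Let it appear in row $x$ of the first square and in column $y$ of the second. Then it appears on a cell $(x,y')$ of the first square with $y'\neq y$, and on a cell $(x',y)$ of the second with $x'\neq x$. These cells are adjacent, a contradiction.

    For (b), consider a coloring of a square with value $1$, and let $\chi-g$ be the number of $0$-flat colors. Then $g\geq2$, and at least $g$ rows contain none of these colors. These rows have at least $g(\chi-1)$ off-diagonal cells. They use only the other $\chi-2+g$ colors, each of which lies within one column. Since $g(\chi-1)>\chi-2+g$, two distinct cells $(x,y)$ and $(x',y)$ with $x,x'\neq y$ have the same color. An exclusion link joins $(x,y)$ in one square to $(x',y)$ in the other, so the two squares cannot both have this coloring.
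\end{proof}

Next, we enforce that exactly one of three literals is true. Take a new cube. Its $i$-th \emph{face} consists of the points whose two coordinates other than $a_i$ are equal. This is a square, whose row is the common value and whose column is $a_i$. We join the $i$-th face to the square of the $i$-th literal by an equality link, transposing that square if the literal is negated.

If only the $i$-th literal is true, the coloring $a\mapsto a_i$ of the cube extends the honest colorings. Conversely, in any proper coloring, the cube has a dominant coordinate $i$ by Lemma~\ref{lem:cube}. Flat colors remain flat on a face, so face $i$ has value $1$ and the other two faces have value $0$. By Lemma~\ref{lem:links}(a), the values of the squares satisfy the constraint.

A gate $z=x\wedge y$ is expressed by the exactly-one constraints $(z,p,\neg x)$, $(z,q,\neg y)$, and $(p,q,w)$, where $p,q,w$ are new variables. Hence, a circuit of size $M$ yields a graph on $O(M)$ vertices with two properties. Every input gives a $\chi$-coloring that is honest on all variables. In every proper coloring, the values of the squares form a correct evaluation of the circuit.

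\subsection{The Reduction}

We connect the two players through the binary representation of an index, as in the bit-gadget of \cite{ACKP21}. The input is stored on edge-disjoint cliques, as in \cite{HSSW12}.

\begin{restated}{thm:threshold}
    For every fixed $\chi\geq3$, coloring $\chi$-colorable graphs with $2\chi-2$ colors requires $\Omega(n^2/\log^2 n)$ rounds. For every fixed $k\geq1$, any graph $G$ can be colored with $k(\chi(G)-1)+1$ colors in $\Ot(n^{1+1/k})$ rounds.
\end{restated}

\begin{proof}
    The upper bound is Lemma~\ref{lem:upper}(a). For the lower bound, let $N$ be a large power of two, and fix a set $A\subseteq\F_N$ of size $(2\chi-2)^{\chi^2}+1$. Consider a circuit whose input is $j=(j_1,j_2)\in\F_N^2$, written with $2\log_2N$ bits. It has a separate output $u_{a,s}$ for each $a\in A$ and $s\in\F_N$, which is true if and only if $j_1+aj_2=s$. One binary decoder for each $a$ gives such a circuit of size $O(N)$.

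    Two players hold sets $X_1,X_2\subseteq\F_N^2$, and each builds a copy of the graph of this circuit. For $a\neq a'$, there is exactly one input $j$ that makes both $u_{a,s}$ and $u_{a',s'}$ true. Player $i$ joins these two squares by an exclusion link if $j\notin X_i$. Finally, we join corresponding input bits of the two copies by equality links. The graph is connected and has $n=\Theta(N)$ vertices, and $O(\log N)$ edges join the two players.

    If $j\in X_1\cap X_2$, no exclusion link joins two outputs that are true on input $j$. Hence, the graph is $\chi$-colorable. Conversely, suppose that it has a proper $(2\chi-2)$-coloring. The values of the squares describe correct evaluations of both circuits on the same input $j$. Each player thus has $|A|$ output squares of value $1$, and two of them are colored identically by the choice of $|A|$. By Lemma~\ref{lem:links}(b), these two are not joined by an exclusion link. Therefore, $j\in X_1\cap X_2$.

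    The players can now solve disjointness by simulating an $R$-round algorithm and checking its output. By Proposition~\ref{prop:disj}, $R\log^2 n=\Omega(N^2)$.
\end{proof}

\section{The Approximation Ratio} \label{sec:ratio}

In this section, we prove the lower bounds of Theorems~\ref{thm:ratio} and~\ref{thm:large}. Here, $n$ is a size parameter, and our graphs have $n^{1+o(1)}$ nodes. This does not affect the stated exponents.

\subsection{From Labelings to Colorings}

It is convenient to work with the following intermediate problem.

\begin{definition}[Labeling Instance]
    A labeling instance consists of a set of sites, a set of labels for each site, and a set of links, which are pairs of distinct sites. Each link specifies which pairs of labels conflict. A labeling of some of the sites is consistent if no link has conflicting labels at its two ends.
\end{definition}

We turn such an instance into a graph by allowing all shifts of a labeling. This idea is due to Lund and Yannakakis (1994) \cite{LY94} and Khanna, Linial, and Safra (2000) \cite{KLS00}. Our version puts no edges between unlinked sites, which keeps the cuts small.

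Let $t\geq4$, and let $p$ be a prime that is at least $t$ and at least the size of every label set. We identify labels with elements of $\F_p$. For $\tau\in[t]$, let $e_\tau=(1,\tau,\tau^2,\tau^3)\in\F_p^4$. Any four of these vectors are linearly independent.

The graph has a vertex $(x,\tau,z)$ for every site $x$, every $\tau\in[t]$, and every $z\in\F_p^4$. For each pair $(x,\tau)$, the $p^4$ vertices form a clique. If $\tau\neq\tau'$, and $x'$ is equal or linked to $x$, we join $(x,\tau,z)$ to $(x',\tau',z')$ unless
\begin{equation} \label{eq:shift}
    z-\ell e_\tau=z'-\ell'e_{\tau'}
\end{equation}
for some labels $\ell$ of $x$ and $\ell'$ of $x'$. These labels must be equal if $x=x'$, and must not conflict if $x\neq x'$. There are no other edges.

Each link creates at most $(tp^4)^2$ edges. Moreover, \eqref{eq:shift} holds for at most $p^2$ values of $z'$. Hence, the graph has constant diameter whenever the graph of links does.

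\begin{lemma} \label{lem:shift}
    The graph $G$ above has the following properties.
    \begin{enumerate}
        \item[(a)] If there is a consistent labeling of all sites, then $\chi(G)\leq p^4$.
        \item[(b)] Let $\nu$ be a probability distribution on the sites. If every consistent labeling labels a set of measure at most $\sigma$, then $\chi(G)\geq p^4/(\sigma+3/t)$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    For (a), let $\ell_x$ be the label of $x$, and give $(x,\tau,z)$ the color $z-\ell_xe_\tau$. This coloring is proper by \eqref{eq:shift}.

    For (b), give $(x,\tau,z)$ the weight $\nu(x)/t$, so that the total weight is $p^4$. It suffices to show that every independent set $I$ has weight at most $\sigma+3/t$. Call a site $x$ \emph{heavy} if $I$ meets at least four of its cliques. The other sites contribute at most $3/t$.

    Let $x$ be heavy, and let $(x,\tau,z_\tau)$ be its vertices in $I$. For any two of them, $z_\tau-z_{\tau'}=\ell_{\tau\tau'}(e_\tau-e_{\tau'})$ for some label $\ell_{\tau\tau'}$. Summing these equations around a triple, linear independence shows that its three labels are equal. Hence, there are a label $\ell_x$ and a vector $o_x$ with $z_\tau=o_x+\ell_xe_\tau$ for all of these vertices.

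    Now let $x$ and $x'$ be heavy and linked. Choose four distinct indices such that $I$ meets the cliques $(x,\tau_1)$, $(x,\tau_2)$, $(x',\tau_3)$, and $(x',\tau_4)$. By \eqref{eq:shift}, there are nonconflicting labels $\ell$ and $\ell'$ with
    \[
        o_x-o_{x'}=(\ell-\ell_x)e_{\tau_1}-(\ell'-\ell_{x'})e_{\tau_3}.
    \]
    Similarly, $o_x-o_{x'}$ lies in the span of $e_{\tau_2}$ and $e_{\tau_4}$. By linear independence, it is zero, so $\ell=\ell_x$ and $\ell'=\ell_{x'}$. Therefore, $x\mapsto\ell_x$ is a consistent labeling of the heavy sites, and they contribute at most $\sigma$.
\end{proof}

\subsection{The Membership Gadget}

Fix constants $k\geq1$ and $\varepsilon\in(0,1)$. A \emph{witness} is a tuple $w=(w_0,\dots,w_k)$ of integers, each written with $\lceil3\log_2n\rceil$ bits. Let $L=O(\log n)$ be the length of $\Enc(w)$, and let $\delta=\delta_0/5$.

The next lemma gives a labeling instance that forces $w_i$ into a given set $X$. It uses the sphere construction of Behrend \cite{Beh46}, in the manner of Ruzsa and Szemer\'edi \cite{RS78}. Its labels are local views of a proof \cite{FGL96}, and its gap is amplified by a disperser \cite{Zuc96}.

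\begin{lemma} \label{lem:gadget}
    Let $i\in\{0,\dots,k\}$ and $1\leq s\leq n$, and let $\theta\in(0,1/2]$ satisfy $\log(1/\theta)=O(\log^{1-\varepsilon}n)$. There are positive integers $K\geq s^2/n^{o(1)}$ and $N\leq s\cdot n^{o(1)}$ such that the following holds.

    For each $X\subseteq[K]$, there is a labeling instance $\mathcal{M}(X)$ with $N$ pairwise linked sites and $n^{o(1)}$ labels per site. Each site $x$ has a set $Q(x)\subseteq[L]$ of public positions, and each of its labels specifies a bit for every position in $Q(x)$. Only the conflicts depend on $X$. Moreover:
    \begin{enumerate}
        \item[(a)] For every witness $w$ with $w_i\in X$, there is a consistent labeling of all sites whose specified bits agree with $\Enc(w)$.
        \item[(b)] For every consistent labeling of at least $\theta N$ sites, there is a witness $w$ with $w_i\in X$ such that all specified bits agree with $\Enc(w)$ outside a set of at most $\delta L$ positions.
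        \item[(c)] The sets $Q(x)$ of any $\theta N$ or more sites cover all but at most $\delta L$ positions.
    \end{enumerate}
\end{lemma}

\begin{proof}
    \emph{The grid.} Let $m=\lceil\log^{1-\varepsilon/2}n\rceil$ and $C=\lceil s^{1/m}\rceil$. By the pigeonhole principle, there is a set $U\subseteq[C]^m$ of at least $C^m/(mC^2)$ vectors with the same squared norm $\Lambda$. Let $c_1\geq2/\delta_0$ be a constant multiple of $c_0$, and let $A=[c_1mC]^m$ and $h=|A|/c_0$. For each $u\in U$, all but at most a $\delta_0/2$ fraction of the points $a\in A$ satisfy $a+u\in A$.

    Since $C$ and $m^m$ are $n^{o(1)}$, we have $s\leq h\leq|A|\leq s\cdot n^{o(1)}$ and $|U|\geq s/n^{o(1)}$. Let $K=|U|h$, and identify $[K]$ with $U\times[h]$. We regard $X$ as a table with rows $X_u\in\{0,1\}^h$. For $\pi\in\{0,1\}^h$, we index the bits of $\Enc(\pi)$ by $A$.

    \emph{The circuit.} For a witness $w$ with $w_i=(u,v)\in[K]$ and a string $\pi\in\{0,1\}^h$, define the \emph{blocks}
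    \[
        B_a=\Enc\bigl(\langle a,u\rangle,\ \Enc(\pi)_a\bigr)\qquad(a\in A).
    \]
    Here, the inner product is written in binary, so that all blocks have the same length $\beta=O(\log^{\varepsilon/2}n)$. Let $r=\lceil|A|\beta/L\rceil$. Consider a circuit whose input consists of $r$ strings of length $L$ and $|A|$ strings of length $\beta$. It accepts if, for some such $w$ and $\pi$ with $\pi_v=1$, the input consists of $r$ copies of $\Enc(w)$ and the blocks $B_a$.

    This circuit does not depend on $X$. It can read $w$ and $\pi$ from its input because the code is systematic. It then looks up $u$ in a table, encodes everything again, and compares. Its size is therefore $|A|\log^{O(1)}n$. For large $n$, we have $|A|\beta\geq L$, so its input length is at most $\min\{2rL,3|A|\beta\}$.

    Apply Proposition~\ref{prop:pcpp} with $\delta_1=\delta_0^2/30$, and identify the $r$ strings of length $L$ with a single string $y$. The variables are now the bits of $y$, the bits of the blocks, and the auxiliary bits.

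    \emph{The sites.} We have three lists: the tests, the blocks, and the positions of $y$. Let $M$ be the length of the longest list, and let $N=\lceil M/\theta\rceil$ and $\delta_2=\min\{\gamma/2,\delta_0/10\}$. Each site \emph{reads} $b$ independent uniformly random items from each list, and $Q(x)$ is the set of positions that $x$ draws from the third list.

    Let $j=\lceil\theta N\rceil\geq M$. The probability that some $j$ sites miss more than a $\delta_2$ fraction of some list is at most
    \[
        3\binom{N}{j}2^M(1-\delta_2)^{bj}\leq3\left(\frac{2e}{\theta}\,e^{-\delta_2b}\right)^j,
    \]
    which is less than $1$ for some $b=O(\log(1/\theta))$. We fix a choice for which this event does not occur. This gives (c).

    A label of a site is an assignment to all variables in the items that it reads, such that its tests pass and its blocks are codewords. There are $2^{O(b\beta)}=n^{o(1)}$ labels. For $u\in U$ and $a,a+u\in A$, call $B_a=\Enc(g,\xi)$ and $B_{a+u}=\Enc(g',\xi')$ a \emph{forbidden pair} if
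    \[
        g'-g=\Lambda\quad\text{and}\quad\xi\neq\Enc(X_u)_a.
    \]
    Two labels conflict if they disagree on a variable, or if the blocks read by the two sites include a forbidden pair.

    \emph{Completeness.} Let $w_i=(u,v)\in X$, and take $\pi=X_u$. The resulting input is accepted, so it has an extension that passes all tests. We label every site according to this assignment. For $u'\in U$, the blocks at $a$ and $a+u'$ have $g'-g=\langle u',u\rangle$. This equals $\Lambda$ only if $u'=u$, because all vectors in $U$ have the same norm. In that case, $\xi=\Enc(X_u)_a$. Hence, there is no forbidden pair, and (a) holds.

    \emph{Soundness.} A consistent labeling of at least $\theta N\geq2$ sites defines a partial assignment with no forbidden pair among the blocks that are read. Complete it arbitrarily. It fails at most a $\delta_2<\gamma$ fraction of the tests. Hence, the input is within relative distance $\delta_1$ of the accepted input for some $w$ and $\pi$, where $w_i=(u,v)$ and $\pi_v=1$. In particular, $y$ differs from $\Enc(w)$ in at most $2\delta_1L\leq\delta L$ positions.

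    Call $a\in A$ \emph{good} if its block is read by a labeled site and equals the corresponding block of the accepted input. A block that is read is a codeword, so if it is wrong, it is wrong in at least $\delta_0\beta$ bits. Therefore, the fraction of points that are not good is at most $\delta_2+3\delta_1/\delta_0\leq\delta_0/5$.

    Suppose that $(u,v)\notin X$. Then $\pi\neq X_u$, so $\Enc(\pi)_a\neq\Enc(X_u)_a$ for at least a $\delta_0$ fraction of the points $a$. Since $\delta_0/2+2\delta_0/5<\delta_0$, one of these points has $a+u\in A$ with both $a$ and $a+u$ good. Their blocks form a forbidden pair, a contradiction. This proves (b).
\end{proof}

\subsection{Connecting Gadgets}

We connect different gadgets by \emph{public links}. On a public link between sites $x$ and $x'$, two labels conflict if they specify different bits for a position in $Q(x)\cap Q(x')$. Two gadgets are \emph{fully linked} if every site of one has a public link to every site of the other. Two gadgets with the same parameters $i,s,\theta$ are \emph{matched} if each site has a public link to its own copy. Note that matching creates only $N$ links.

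Given a consistent labeling, we call a gadget \emph{active} if at least a $\theta$ fraction of its sites are labeled. For each active gadget, we fix a witness as in Lemma~\ref{lem:gadget}(b).

\begin{lemma} \label{lem:agree}
    In a consistent labeling, the following hold.
    \begin{enumerate}
        \item[(a)] Two fully linked active gadgets have the same witness.
        \item[(b)] Suppose that $g$ active gadgets are pairwise matched and have distinct witnesses. Then their fractions of labeled sites sum to at most $1+g^2\theta$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    For (a), Lemma~\ref{lem:gadget}(c) shows that all but $2\delta L$ positions are specified by both gadgets, and the links force the specified bits to agree. The encodings of the two witnesses thus differ in at most $4\delta L<\delta_0L$ positions, so the witnesses are equal.

    If two matched gadgets have at least $\theta N$ labeled sites in common, the same argument applies to the common sites. In (b), the $g$ sets of labeled sites therefore have pairwise intersections smaller than $\theta N$. By inclusion--exclusion, their sizes sum to at most $N+g^2\theta N$.
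\end{proof}

\subsection{The Layered Construction}

Fix $\rho<k+1$, and choose a constant integer $t\geq4$ such that
\begin{equation} \label{eq:t}
    \frac{1}{k+1}+\frac{2k+4}{t}<\frac{1}{\rho}.
\end{equation}
Let $\theta=t^{-2k}$ and $T=n^{1+1/(2^k-1)}$. For $i=0,\dots,k$, let $s_i=T^{1-2^{-i}}$. Then $s_0=1$, $s_k=n$, and
\begin{equation} \label{eq:sizes}
    s_i^2/s_{i-1}=T\qquad(i=1,\dots,k).
\end{equation}
Let $\mathcal{M}_i$, $K_i$, and $N_i$ be given by Lemma~\ref{lem:gadget} with parameters $i$, $s_i$, $\theta$, and $\varepsilon=1/2$.

The input consists of $k$ disjointness instances, where the $i$-th instance is $X_{i,1},\dots,X_{i,t}\subseteq[K_i]$. For every $\lambda\in[t]^k$, we create $k+1$ gadgets. The gadget $(\lambda,0)$ is a copy of $\mathcal{M}_0([K_0])$, and the gadget $(\lambda,i)$ for $i\geq1$ is a copy of $\mathcal{M}_i(X_{i,\lambda_i})$. We connect them as follows.
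\begin{itemize}
    \item The gadgets $(\lambda,i)$ and $(\lambda,i')$ are fully linked for all $i\neq i'$.
    \item The gadgets $(\lambda,i)$ and $(\lambda',i)$ are matched if $\lambda\neq\lambda'$ agree in their first $i$ entries.
\end{itemize}
Let $G$ be the graph of Lemma~\ref{lem:shift} for this labeling instance, with the same $t$ and with a prime $p=n^{o(1)}$. It has $n^{1+o(1)}$ nodes. It has constant diameter, because all gadgets $(\lambda,0)$ are matched.

\begin{lemma} \label{lem:gap}
    If each of the $k$ instances has a common element, then $\chi(G)\leq p^4$. If each of them consists of pairwise disjoint sets, then $\chi(G)>\rho p^4$.
\end{lemma}

\begin{proof}
    In the first case, let $w_0=1$, and let $w_i$ be a common element of the $i$-th instance. Label every gadget by Lemma~\ref{lem:gadget}(a). All specified bits agree with $\Enc(w)$, so the labeling is consistent, and Lemma~\ref{lem:shift}(a) applies.

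    In the second case, fix a consistent labeling, and let $\sigma_{\lambda,i}$ be the fraction of labeled sites in $(\lambda,i)$. Call an active gadget $(\lambda,i)$ \emph{shadowed} if $(\lambda,i')$ is active for some $i'>i$. By Lemma~\ref{lem:agree}(a), the witness $w$ of a shadowed gadget then satisfies $w_{i'}\in X_{i',\lambda_{i'}}$.

    Fix $i<k$ and the first $i$ entries of $\lambda$. This leaves $t^{k-i}$ pairwise matched gadgets $(\lambda,i)$. For a given $w$ and $i'>i$, disjointness allows at most one value of $\lambda_{i'}$ with $w_{i'}\in X_{i',\lambda_{i'}}$. Hence, at most $kt^{k-i-1}$ of these gadgets are shadowed and have witness $w$. For each witness that occurs, select the shadowed gadget with the largest fraction. By Lemma~\ref{lem:agree}(b), the selected fractions sum to at most $1+t^{2k}\theta=2$. Therefore, the fractions of all shadowed gadgets in this group sum to at most $2kt^{k-i-1}$.

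    For each $i$, the shadowed gadgets thus contribute at most $2k/t$ to the average of $\sigma_{\lambda,i}$ over $\lambda$. The inactive gadgets contribute at most $\theta$. Finally, each $\lambda$ has at most one gadget that is active and not shadowed. Let $\nu$ choose a uniformly random gadget and then a uniformly random site in it. The labeled sites have measure
    \[
        \frac{1}{(k+1)t^k}\sum_{\lambda,i}\sigma_{\lambda,i}\leq\frac{1}{k+1}+\theta+\frac{2k}{t}.
    \]
    Since $\theta\leq1/t$, the claim follows from Lemma~\ref{lem:shift}(b) and \eqref{eq:t}.
\end{proof}

\subsection{The Lower Bounds}

It remains to pass from the gap to communication. We apply the multiparty simulation of \cite{EGK20} to each of the $k$ instances, with a different partition each time.

\begin{restated}{thm:ratio}
    Fix an integer $k\geq1$ and $\rho\in[k,k+1)$. Then $\rho$-approximate coloring can be solved in $\Ot(n^{1+1/(2^k-1)})$ rounds. It requires $n^{1+1/(2^k-1)-o(1)}$ rounds, even on graphs of constant diameter.
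\end{restated}

\begin{proof}
    The upper bound is Lemma~\ref{lem:upper}(b). For the lower bound, let $c>0$ be a sufficiently small constant, depending on $k$ and $t$.

    We claim that, for each $i\in[k]$, there are a distribution $\mathcal{Y}_i$ on intersecting instances over $[K_i]$ and a distribution $\mathcal{N}_i$ on disjoint instances with the following property. For every protocol with at most $cK_i$ bits, the acceptance probability on $\mathcal{Y}_i$ exceeds that on $\mathcal{N}_i$ by at most $\frac{1}{2k}$. Otherwise, by the minimax theorem, a single randomized protocol of this cost would have a gap of more than $\frac{1}{2k}$ between every intersecting instance and every disjoint instance. Repeating it $O(k^2)$ times and applying a threshold would contradict Proposition~\ref{prop:disj}.

    Consider an $R$-round algorithm, and say that it \emph{accepts} if it outputs a proper coloring with colors at most $\rho p^4$. Let $q_i$ be its acceptance probability when the instances are independent, the first $i$ are drawn from $\mathcal{N}_1,\dots,\mathcal{N}_i$, and the others are drawn from $\mathcal{Y}_{i+1},\dots,\mathcal{Y}_k$. By Lemma~\ref{lem:gap}, $q_0\geq2/3$ and $q_k=0$. Hence, $q_{i-1}-q_i>\frac{1}{2k}$ for some $i$.

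    This gives a protocol for the $i$-th instance. The players sample the other instances with public randomness, and player $a$ simulates all gadgets with $\lambda_i=a$. The set $X_{i,a}$ affects only the edges inside these gadgets. A link between different players joins matched gadgets $(\lambda,i')$ and $(\lambda',i')$ with $\lambda_i\neq\lambda'_i$, which forces $i'<i$. Hence, there are $O(N_0+\dots+N_{i-1})\leq s_{i-1}n^{o(1)}$ such links, and each creates $n^{o(1)}$ fixed edges.

    The protocol thus uses at most $Rs_{i-1}n^{o(1)}$ bits. By the claim, this exceeds $cK_i\geq s_i^2/n^{o(1)}$. Therefore, $R\geq T/n^{o(1)}$ by \eqref{eq:sizes}.
\end{proof}

For growing ratios, a single layer with many players is enough.

\begin{restated}{thm:large}
    An $O(\log\log n)$-approximate coloring can be computed in $\Ot(n)$ rounds. For every fixed $\varepsilon\in(0,1)$, $2^{\log^{1-\varepsilon}n}$-approximate coloring requires $n^{1-o(1)}$ rounds, even on graphs of constant diameter.
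\end{restated}

\begin{proof}
    The upper bound is Lemma~\ref{lem:upper}(c). For the lower bound, let $\rho=2^{(2\log n)^{1-\varepsilon}}$, which bounds the permitted ratio on graphs with at most $n^2$ nodes. Let $t=\lceil7\rho\rceil$, and apply Lemma~\ref{lem:gadget} with $k=i=1$, $s=n$, and $\theta=t^{-2}$. Given $X_1,\dots,X_t\subseteq[K]$, player $a$ builds $\mathcal{M}(X_a)$, and we match every two of these gadgets. Let $G$ be the graph of Lemma~\ref{lem:shift}, with the same $t$ and with $p=n^{o(1)}$. It has constant diameter and $n^{1+o(1)}$ nodes, and $n^{1+o(1)}$ edges join different players.

    If the sets have a common element, then $\chi(G)\leq p^4$ as before. If they are pairwise disjoint, different active gadgets have different witnesses. By Lemma~\ref{lem:agree}(b), the fractions of labeled sites over all gadgets sum to at most $t\theta+1+t^2\theta\leq3$. Lemma~\ref{lem:shift}(b), with the uniform distribution, gives $\chi(G)\geq p^4t/6>\rho p^4$.

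    An $R$-round algorithm therefore solves disjointness with $Rn^{1+o(1)}$ bits. Since $K/(t\log t)\geq n^{2-o(1)}$, Proposition~\ref{prop:disj} gives $R\geq n^{1-o(1)}$.
\end{proof}

\section{Conclusion} \label{sec:conclusion}

We showed that coloring $\chi$-colorable graphs in the CONGEST model is near-quadratic exactly up to $2\chi-2$ colors, for every fixed $\chi\geq3$. On general graphs, we found the optimal exponent for every constant approximation ratio, and we showed that polylogarithmic ratios still require almost linear time.

Our lower bounds for ratios of $2$ and above need a growing chromatic number. We expect the problem to remain superlinear without this.

\begin{conjecture}
    For every fixed $c\geq3$, there is $\varepsilon>0$ such that coloring $3$-colorable graphs with $c$ colors requires $\Omega(n^{1+\varepsilon})$ rounds in the CONGEST model.
\end{conjecture}

The first open case has $2\chi-1$ colors. Our algorithms take $\Ot(n^{3/2})$ rounds there and $\Ot(n^{4/3})$ rounds with one more color, and we believe that this difference is real.

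\begin{conjecture}
    For every fixed $\chi\geq3$, coloring $\chi$-colorable graphs with $2\chi-1$ colors requires $n^{3/2-o(1)}$ rounds in the CONGEST model.
\end{conjecture}

\end{document}
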